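# Minimax rates for internal regret using non-concurrent observations in multi-armed bandits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Internal regret is the most that a learner could have gained by replacing every use of one arm with another arm. Controlling it is the classical route to correlated equilibrium, but its dependence on the number of arms has remained undetermined. With $K$ arms and $T$ rounds, the best upper bounds known to us are of order $\sqrt{T\log K}$ under full information and $\sqrt{KT\log K}$ under bandit feedback, against a lower bound of order $\sqrt T$. In this paper, we determine both minimax rates against adaptive adversaries, up to absolute constants, for all $K$ and $T$. The rate is $\min\{\lceil T/K\rceil,\sqrt{T\log K}\}$ under bandit feedback and $\min\{\lceil T/K\rceil,\sqrt T\}$ under full information. Bandit feedback therefore costs at most a factor $\sqrt{\log K}$, and under full information no growth in $K$ is needed. The bandit result parallels an idea from platform trials: observations made outside a comparison population add precision when membership in that population is random given time, and add none when it is determined by time. The upper bounds are attained by explicit polynomial-time rules, and the square-root bounds persist when arms enter and leave.

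## 1 Introduction

Internal regret is a criterion for sequential decisions that compares each arm with every alternative over the rounds in which that arm was chosen (Foster and Vohra, 1997, 1999; Hart and Mas-Colell, 2000). When all players in a repeated game keep it small, their empirical distribution of play is close to satisfying every inequality that defines a correlated equilibrium. It also has a direct meaning in a multi-arm trial. It is the largest total benefit that would have followed from giving treatment $j$ to the patients who received treatment $i$, maximized over the pair $(i,j)$.

Three questions are basic. *How must internal regret grow with the number of arms? How much is lost when only the outcome of the chosen arm is seen? Which observations should be used to compare a given pair of arms?*

Under full information, the standard upper bound is of order $\sqrt{T\log K}$ (Cesa-Bianchi and Lugosi, 2003; Stoltz and Lugosi, 2005). Stoltz (2005) proved a lower bound of order $\sqrt T$, which left open whether the logarithm is needed. Under bandit feedback, the best upper bounds known to us are of order $\sqrt{KT\log K}$ (Stoltz, 2005; Gaillard et al., 2023). Both upper bounds resemble the rates for external regret, where the factors $\sqrt{\log K}$ and $\sqrt K$ are unavoidable.

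Our framing follows the analysis of non-concurrent controls by Santacatterina et al. (2024). They target a treatment effect within the population for which a treatment was available, and derive two efficient influence functions for it. One uses only the controls in that population. The other uses all controls, weighted by the probability of belonging to the population given entry time and covariates. The two coincide when membership is a deterministic function of entry time, and pooling can improve precision when it is random. They do not consider regret or adaptive allocation.

In this paper, we draw a similar distinction for all $K(K-1)$ comparisons that make up internal regret. A randomized learner makes membership in each comparison population random. We show that pooling then reduces the relevant aggregate second moment from $K-1$ to at most $1$, which removes the factor $\sqrt K$ from the bandit bound. For the converse, we force the learner through many comparisons that occupy disjoint periods, so that nothing can be borrowed between them. This shows that the remaining factor $\sqrt{\log K}$ is necessary. Finally, we prove that this factor disappears under full information. Table 1 summarizes the results, and all proofs are in the Supplementary Material.

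**Table 1.** Order of the expected internal regret when $T\ge K^2\log K$.

| Feedback | Earlier lower bound | Earlier upper bound | Minimax rate (Theorem 1) |
|---|---|---|---|
| Full information | $\sqrt T$ | $\sqrt{T\log K}$ | $\sqrt T$ |
| Bandit | $\sqrt T$ | $\sqrt{KT\log K}$ | $\sqrt{T\log K}$ |

## 2 Notation and setup

There are $K\ge2$ arms, indexed by $[K]=\{1,\dots,K\}$, and $T\ge1$ rounds. In round $t$, an adversary chooses a loss vector $\ell_t\in[0,1]^K$ and the learner draws an arm $A_t$ from a distribution $p_t$. The adversary may randomize and may use the entire past. Given the past, $A_t$ and $\ell_t$ are independent.

Under *full information* the learner then observes $\ell_t$. Under *bandit feedback* it observes only $\ell_t(A_t)$. No restriction is placed on how the losses drift over time. We write $\mathsf E_t$ for expectation over $A_t$ given the past and $\ell_t$, and $x^+=\max(x,0)$. Logarithms are natural unless a base is shown.

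### 2.1 A model with arms that enter and leave

Our upper bounds hold in a larger model. At the start of round $t$, the adversary announces a nonempty set $S_t\subseteq[K]$ of available arms, and $p_t$ must be supported on $S_t$. We regard $S_t$ as part of the past in round $t$. The *standard model* is the case $S_t=[K]$ for all $t$.

## 3 Definition and minimax rate of internal regret

**Definition 1 (Internal regret).** For $i,j\in[K]$ and $t\le T$, let

$$R_{ij}(t)=\sum_{s=1}^t \mathbb 1\{A_s=i,\ j\in S_s\}\{\ell_s(i)-\ell_s(j)\},\qquad \mathsf{IR}=\max_{i,j}R_{ij}(T).$$

Since $R_{ii}=0$, we have $\mathsf{IR}\ge0$. In the standard model this is the usual internal regret. The version with availability is that of Gaillard et al. (2023).

Let $\mathcal R^{\rm full}(K,T)$ and $\mathcal R^{\rm band}(K,T)$ denote the infimum over learners of the supremum over adversaries of $\mathsf E(\mathsf{IR})$ in the standard model, under the two kinds of feedback.

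**Theorem 1 (Minimax internal regret).** *There is an absolute constant $c>0$ such that, for all $K\ge2$ and $T\ge1$,*

$$c\min\{\lceil T/K\rceil,\sqrt{T\log K}\}\ \le\ \mathcal R^{\rm band}(K,T)\ \le\ 8\min\{\lceil T/K\rceil,\sqrt{T\log K}\},$$

$$c\min\{\lceil T/K\rceil,\sqrt{T}\}\ \le\ \mathcal R^{\rm full}(K,T)\ \le\ 6\min\{\lceil T/K\rceil,\sqrt{T}\}.$$

The term $\lceil T/K\rceil$ is attained by playing the arms in rotation. The theorem shows that rotation is rate-optimal until $T$ is of order $K^2$ under full information, and of order $K^2\log K$ under bandit feedback. Beyond these horizons, the rules of Section 5 are rate-optimal.

## 4 Relation to earlier approaches

Rules with small internal regret usually assign a weight to each ordered pair of arms and play a stationary distribution of the resulting Markov chain (Foster and Vohra, 1999; Hart and Mas-Colell, 2000). Cesa-Bianchi and Lugosi (2003) analyzed polynomial and exponential weights. Our full-information rule belongs to their polynomial family. Their bound for a fixed exponent grows polynomially in $K$, and our contribution is Lemma 2, which removes this dependence.

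For bandit feedback, Hart and Mas-Colell (2001) established consistency. Our rule uses exponential weights on pairs, as in Stoltz and Lugosi (2005), and importance weighting, as in Auer et al. (2002). We bias the importance weights by the implicit exploration method of Kocák et al. (2014) and Neu (2015), with a bias that depends on the pair.

Swap regret allows all arms to be replaced at once. Its bandit upper bounds are of order $K\sqrt T$ up to logarithms (Stoltz, 2005; Ito, 2020; Jin et al., 2021), and those analyses also use stationarity to control importance weights. Dagan et al. (2024) give a better bound for short horizons. Recent work extends swap regret to combinatorial bandits (Kontogiannis et al., 2026) and obtains faster rates in self-play (Tsuchiya, 2026). These results do not yield the bounds in Theorem 1.

Our bandit lower bound draws on three earlier ideas. Blum and Mansour (2007) used an adversary that reacts to the number of plays of each arm. Dagan et al. (2024) and Peng and Rubinstein (2024) arranged arms in trees. Gerchinovitz and Lattimore (2016) used a change of measure to bound the probability of large regret from below.

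## 5 Estimation and control of internal regret

Let $w_{ij}\ge0$ be weights on pairs from a set $S$ of arms, with $w_{ii}=0$. A distribution $p$ on $S$ is *balanced* for $w$ if

$$\sum_{i\in S}p_iw_{ij}=p_j\sum_{k\in S}w_{jk}\qquad\text{for all }j\in S.\tag{1}$$

This says that $p$ is stationary for the Markov chain with jump rates $w$. Such a $p$ always exists and can be computed in polynomial time. It is strictly positive if all off-diagonal weights are positive. Multiplying (1) by $g_j$ and summing gives

$$\sum_{i,j\in S}p_iw_{ij}(g_i-g_j)=0\qquad\text{for every }g\in\mathbb R^S.\tag{2}$$

### 5.1 Concurrent and pooled estimators

Fix a round, and suppose that the off-diagonal weights are positive and sum to one. The learner observes the first term of $\mathbb 1\{A=i\}\{\ell(i)-\ell(j)\}$. It must estimate the second, whose mean is $p_i\ell(j)$.

By (1), the learner can draw $A\sim p$ in two steps. It first draws $I\sim p$. It then sets $A=j$ with probability $w_{Ij}$ for each $j\ne I$, and sets $A=I$ otherwise. In the language of Santacatterina et al. (2024), the round is the entry time, $\{I=i\}$ is the concurrent population, and $j$ is the control. The control weights in their two influence functions (their Theorem 3) correspond to two unbiased estimators of $p_i\ell(j)$:

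$$\frac{\mathbb 1\{I=i,\ A=j\}}{w_{ij}}\,\ell(j)\quad\text{(concurrent)},\qquad\qquad \mathbb 1\{A=j\}\,\frac{p_i}{p_j}\,\ell(j)\quad\text{(pooled)}.$$

When $\ell(j)=1$, their second moments are $p_i/w_{ij}$ and $p_i^2/p_j$. What enters a regret bound is the $w$-weighted average of these second moments. For the concurrent estimator it equals $|S|-1$. For the pooled estimator it is at most $1$, by the next lemma.

**Lemma 1 (Gain from pooling).** *If $p$ is strictly positive and balanced for $w$, then*

$$\sum_{i,j\in S}w_{ij}\frac{p_i^2}{p_j}\le\sum_{i,j\in S}w_{ij}.$$

A single ratio $p_i^2/p_j$ can be very large. However, balance makes $p_j$ small only when the weights leaving $j$ are large relative to the flow into $j$, and these weights have a fixed total.

### 5.2 A bandit rule based on the pooled estimator

Fix $\eta\in(0,1]$ and set $\hat R_{ij}(0)=0$ for $i\ne j$. In round $t$:

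**Step 1.** Let $p_t$ be balanced on $S_t$ for the weights $w_{ij}=\exp\{\eta\hat R_{ij}(t-1)\}$, $i\neq j$. Draw $A_t\sim p_t$.

**Step 2.** For distinct $i,j\in S_t$, set

$$\hat R_{ij}(t)=\hat R_{ij}(t-1)+\mathbb 1\{A_t=i\}\,\ell_t(i)-\mathbb 1\{A_t=j\}\,\frac{p_t(i)}{p_t(j)+\eta\,p_t(i)}\,\ell_t(j).$$

Leave all other entries unchanged.

**Theorem 2 (Bandit feedback).** *For every adversary in the model of Section 2.1, this rule satisfies*

$$\mathsf E\exp(\eta\,\mathsf{IR}/2)\le K^2\exp(7\eta^2T/4).$$

*In particular:*

1. *If $\eta=\min\{1,\sqrt{\log(K)/T}\}$, then $\mathsf E(\mathsf{IR})\le8\sqrt{T\log K}$.*
2. *If $\delta\in(0,1)$ and $\eta=\min\{1,\sqrt{\log(K/\delta)/T}\}$, then $\mathsf{IR}\le8\sqrt{T\log(K/\delta)}$ with probability at least $1-\delta$.*

### 5.3 A full-information rule based on cubic weights

Under full information, $R_{ij}(t-1)$ is known. In round $t$, let $p_t$ be any distribution that is balanced on $S_t$ for the weights $w_{ij}=\{R_{ij}(t-1)^+\}^3$. This rule has no tuning parameter. Its analysis rests on a second consequence of balance, with a constant that does not depend on the number of arms.

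**Lemma 2 (A dimension-free inequality).** *Let $x_{ij}\ge0$ with $x_{ii}=0$, and let $p$ be balanced for $w_{ij}=x_{ij}^3$. Then*

$$\sum_{i,j}p_ix_{ij}^2\le4\Big(\sum_{i,j}x_{ij}^4\Big)^{1/2}.$$

**Theorem 3 (Full information).** *For every adversary in the model of Section 2.1, the cubic rule satisfies*

$$\mathsf E\sum_{i,j}\{R_{ij}(T)^+\}^4\le\big(24T+\sqrt{12KT}\big)^2.$$

*In particular, $\mathsf E(\mathsf{IR})\le6\sqrt T$ whenever $T\ge K$.*

The proof also applies when $\mathbb 1\{A_s=i\}$ is replaced by $p_s(i)$, both in Definition 1 and in the rule. The bounds then hold deterministically.

## 6 Efficiency considerations

We now show that neither rule can be improved by more than a constant factor for long horizons. The first part below adapts the two-arm lower bound of order $\sqrt T$ (Stoltz, 2005) to general $K$. The second separates the two kinds of feedback.

**Theorem 4 (Lower bounds).**

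1. *For all $K\ge2$ and $T\ge1$, $\ \mathcal R^{\rm full}(K,T)\ge\min\{T/(4K),\sqrt T/20\}$.*
2. *There are absolute constants $K_0$ and $c'>0$ such that, for $K\ge K_0$ and $T\ge K^2$, $\ \mathcal R^{\rm band}(K,T)\ge c'\min\{T/K,\sqrt{T\log K}\}$.*

**Where borrowing fails.** For part 2, the adversary runs about $\sqrt K$ successive trials. Each compares a new leading arm with one shared arm, called the probe. The probe is usually worse than the leader, but in each trial it is independently better with a small probability. Observations of the probe outside a trial therefore carry no information about that trial.

**Where the logarithm comes from.** If the learner samples the probe heavily in most trials, the probe accumulates regret against one fixed arm. If it samples lightly, then in one of the many trials it is likely to miss that the probe is better. A binary tree of auxiliary arms keeps the fixed arm close in loss to every leader, while limiting the time that the learner can spend away from the leaders.

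## 7 Learning correlated equilibria from observed payoffs

Consider a game with $n$ players, each with at most $K$ actions and a loss function $L_v$ with values in $[0,1]$. A distribution $\mu$ on action profiles is a *correlated $\varepsilon$-equilibrium* in the sense of Hart and Mas-Colell (2000) if, for every player $v$ and every pair $i,j$ of that player's actions,

$$\sum_{a:\,a_v=i}\mu(a)\{L_v(a)-L_v(j,a_{-v})\}\le\varepsilon .$$

**Corollary 1.** *Let $\varepsilon,\delta\in(0,1)$ and $T\ge64\,\varepsilon^{-2}\log(nK/\delta)$. Suppose that each player observes only its own realized loss and independently runs the rule of Section 5.2 with $\eta=\sqrt{\log(nK/\delta)/T}$. Then, with probability at least $1-\delta$, the empirical distribution of play is a correlated $\varepsilon$-equilibrium.*

The earlier bandit bounds give $K/\varepsilon^2$ rounds up to logarithms, so the corollary saves a factor of $K$. It is of interest when $\varepsilon<1/K$, since otherwise the uniform distribution already qualifies. For the stronger notion in which a player may replace all actions at once, one must take $\varepsilon/K$ in place of $\varepsilon$. This recovers the known order $K^2/\varepsilon^2$, up to logarithms.

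## 8 Conclusion

We have determined the minimax internal regret under both full information and bandit feedback, for every number of arms and every horizon. The bandit rate reflects both sides of the role of non-concurrent observations. Pooling across randomized comparison populations removes the polynomial dependence on $K$, and comparisons confined to separate periods force a logarithmic dependence.

The logarithmic lower bound uses an adaptive adversary and the expectation of the maximum over pairs. For oblivious adversaries and $T\ge K^2\log K$, our results place the bandit rate between $\sqrt T$ and $\sqrt{T\log K}$, and we have not determined it within that range.

## References

Auer, P., Cesa-Bianchi, N., Freund, Y. and Schapire, R. E. (2002). The nonstochastic multiarmed bandit problem. *SIAM Journal on Computing* 32, 48–77.

Blum, A. and Mansour, Y. (2007). From external to internal regret. *Journal of Machine Learning Research* 8, 1307–1324.

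Cesa-Bianchi, N. and Lugosi, G. (2003). Potential-based algorithms in on-line prediction and game theory. *Machine Learning* 51, 239–261.

Dagan, Y., Daskalakis, C., Fishelson, M. and Golowich, N. (2024). From external to swap regret 2.0: an efficient reduction for large action spaces. *STOC*. arXiv:2310.19786.

Foster, D. P. and Vohra, R. (1997). Calibrated learning and correlated equilibrium. *Games and Economic Behavior* 21, 40–55.

Foster, D. P. and Vohra, R. (1999). Regret in the on-line decision problem. *Games and Economic Behavior* 29, 7–35.

Gaillard, P., Saha, A. and Dan, S. (2023). One arrow, two kills: a unified framework for achieving optimal regret guarantees in sleeping bandits. *AISTATS*.

Gerchinovitz, S. and Lattimore, T. (2016). Refined lower bounds for adversarial bandits. *NeurIPS*.

Hart, S. and Mas-Colell, A. (2000). A simple adaptive procedure leading to correlated equilibrium. *Econometrica* 68, 1127–1150.

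Hart, S. and Mas-Colell, A. (2001). A reinforcement procedure leading to correlated equilibrium. In *Economics Essays*, Springer.

Ito, S. (2020). A tight lower bound and efficient reduction for swap regret. *NeurIPS*.

Jin, C., Liu, Q., Wang, Y. and Yu, T. (2021). V-learning: a simple, efficient, decentralized algorithm for multiagent RL. arXiv:2110.14555.

Kocák, T., Neu, G., Valko, M. and Munos, R. (2014). Efficient learning by implicit exploration in bandit problems with side observations. *NeurIPS*.

Kontogiannis, A., Pollatos, V., Mertikopoulos, P. and Panageas, I. (2026). Efficient swap regret minimization in combinatorial bandits. arXiv:2602.02087.

Neu, G. (2015). Explore no more: improved high-probability regret bounds for non-stochastic bandits. *NeurIPS*.

Peng, B. and Rubinstein, A. (2024). Fast swap regret minimization and applications to approximate correlated equilibria. *STOC*. arXiv:2310.19647.

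Santacatterina, M., Macchiavelli Girón, F., Zhang, X. and Díaz, I. (2024). Identification and estimation of causal effects using non-concurrent controls in platform trials. arXiv:2404.19118.

Stoltz, G. (2005). *Incomplete Information and Internal Regret in Prediction of Individual Sequences*. PhD thesis, Université Paris-Sud.

Stoltz, G. and Lugosi, G. (2005). Internal regret in on-line portfolio selection. *Machine Learning* 59, 125–159.

Tsuchiya, T. (2026). Sublogarithmic swap regret in multiplayer general-sum games via hybrid regularization. arXiv:2608.04149.

---

# SUPPLEMENTARY MATERIAL

## Proof of Theorem 1

We use Theorems 2–4, which are proved below.

**Upper bounds.** Rotation plays each arm at most $\lceil T/K\rceil$ times, so it gives $\mathsf{IR}\le\lceil T/K\rceil$. This proves both upper bounds when $T<K$. When $T\ge K$, combine it with Theorems 2 and 3.

**Lower bounds.** A bandit learner is also a full-information learner, so $\mathcal R^{\rm band}\ge\mathcal R^{\rm full}$.

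Suppose first that $T<K$. In round 1, give loss $0$ to a uniformly random arm and loss $1$ to the others. Set all later losses to $0$. Then $\mathsf E(\mathsf{IR})=1-1/K\ge1/2$, which proves both lower bounds.

Now let $T\ge K$, so that $\lceil T/K\rceil\le2T/K$. Part 1 of Theorem 4 gives the full-information bound. It also gives the bandit bound if $K<K_0$, because $\log K$ is then bounded, or if $T<K^2$, because $T/K<\sqrt T$ in that case. Part 2 covers the remaining case. ∎

## Proof of Lemma 1

Using $p_i\le1$ and then (1),

$$\sum_{i,j}w_{ij}\frac{p_i^2}{p_j}\le\sum_j\frac1{p_j}\sum_ip_iw_{ij}=\sum_j\sum_kw_{jk}.\qquad∎$$

## Proof of Theorem 2

Fix a round $t$ and distinct $i,j\in S_t$, and drop the index $t$ from $p_t$ and $\ell_t$. All $p_i$ with $i\in S_t$ are positive. Let $r_{ij}$ and $\hat r_{ij}$ be the increments of $R_{ij}$ and $\hat R_{ij}$ in this round. Both increments vanish for pairs not contained in $S_t$. Put

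$$x=\frac{\eta p_i}{p_j+\eta p_i}\in(0,1),\qquad\text{so that}\qquad \frac{x}{1-x}=\frac{\eta p_i}{p_j},\quad \frac{x}{1+x}=\frac{\eta p_i}{p_j+2\eta p_i}.$$

Then

$$\eta\hat r_{ij}=\eta\,\ell(i)\mathbb 1\{A_t=i\}-x\,\ell(j)\mathbb 1\{A_t=j\},$$

$$\eta(r_{ij}-\hat r_{ij})=x\,\ell(j)\mathbb 1\{A_t=j\}-\eta\,\ell(j)\mathbb 1\{A_t=i\}.$$

By convexity and the inequalities $e^{\pm x}\ge1\pm x$, every $y\in[0,1]$ satisfies

$$e^{xy}-1\le y(e^x-1)\le\frac{yx}{1-x},\qquad e^{-xy}-1\le y(e^{-x}-1)\le-\frac{yx}{1+x}.\tag{3}$$

**The estimated regrets.** Since $\eta\le1$, we have $e^{\eta\ell(i)}-1\le\eta\ell(i)+\eta^2$. Also,

$$\frac{p_jx}{1+x}=\frac{\eta p_i}{1+2\eta p_i/p_j}\ge\eta p_i-\frac{2\eta^2p_i^2}{p_j}.$$

With (3), this gives

$$\mathsf E_te^{\eta\hat r_{ij}}-1=p_i(e^{\eta\ell(i)}-1)+p_j(e^{-x\ell(j)}-1)\le\eta p_i\{\ell(i)-\ell(j)\}+\eta^2p_i+2\eta^2\frac{p_i^2}{p_j}.$$

Let $\Phi_t=\sum_{i\ne j}\exp\{\eta\hat R_{ij}(t)\}$. Multiply the last display by $w_{ij}$ and sum over distinct $i,j\in S_t$. The first term sums to zero by (2). The second sums to at most $\eta^2\Phi_{t-1}$. The third sums to at most $2\eta^2\Phi_{t-1}$ by Lemma 1. Hence $\mathsf E_t\Phi_t\le(1+3\eta^2)\Phi_{t-1}$, and

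$$\mathsf E\Phi_T\le K(K-1)e^{3\eta^2T}.\tag{4}$$

**The estimation errors.** By (3) and the bound $e^{-y}\le1-y+y^2/2$ for $y\ge0$,

$$\mathsf E_te^{\eta(r_{ij}-\hat r_{ij})}-1=p_j(e^{x\ell(j)}-1)+p_i(e^{-\eta\ell(j)}-1)\le\eta p_i\ell(j)-\eta p_i\ell(j)+\frac{\eta^2}2=\frac{\eta^2}{2}.$$

Iterating over rounds and summing over pairs,

$$\mathsf E\sum_{i\ne j}\exp\big[\eta\{R_{ij}(T)-\hat R_{ij}(T)\}\big]\le K(K-1)e^{\eta^2T/2}.\tag{5}$$

**Combining the two.** By (4), (5) and the Cauchy–Schwarz inequality,

$$\mathsf E\,e^{\eta\,\mathsf{IR}/2}\le1+\mathsf E\sum_{i\ne j}e^{\eta R_{ij}(T)/2}\le1+K(K-1)e^{7\eta^2T/4}\le K^2e^{7\eta^2T/4}.$$

Jensen's inequality gives $\mathsf E(\mathsf{IR})\le4\eta^{-1}\log K+7\eta T/2$. Markov's inequality gives $\mathsf{IR}\le2\eta^{-1}\log(K^2/\delta)+7\eta T/2$ with probability at least $1-\delta$. Substituting the stated values of $\eta$ proves both claims when $\eta<1$. When $\eta=1$, they follow from $\mathsf{IR}\le T$. ∎

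## Proof of Lemma 2

If $p_j=0$, then (1) forces $p_ix_{ij}=0$ for all $i$. Deleting such indices therefore preserves (1) and the left side of the claim, and does not increase the right side. So we may assume that $p$ is strictly positive. The claim is trivial if $x=0$, and otherwise we may rescale so that $\sum_{i,j}x_{ij}^4=1$.

Apply (2) with $g_i=p_i^{-1/2}$, and separate the pairs according to the sign of $g_j-g_i$:

$$\sum_{p_j<p_i}p_ix_{ij}^3(g_j-g_i)=\sum_{p_j>p_i}p_ix_{ij}^3(g_i-g_j)\le\sum_{p_j>p_i}p_i^{1/2}x_{ij}^3\le\Big(\sum_{p_j>p_i}p_i^2\Big)^{1/4}\le1.$$

Here all sums are over pairs $(i,j)$. The second inequality is Hölder's. The last uses $p_i^2\le p_ip_j$ on the range of summation and $\sum_{i,j}p_ip_j=1$.

Let $\mathcal D=\{(i,j):p_j\le p_i/4\}$. On $\mathcal D$ we have $g_j-g_i\ge g_j/2$. Every term on the left of the last display is nonnegative, so

$$\sum_{\mathcal D}p_ip_j^{-1/2}x_{ij}^3\le2.$$

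By Hölder's inequality,

$$\sum_{\mathcal D}p_ix_{ij}^2=\sum_{\mathcal D}\big(p_ip_j^{-1/2}x_{ij}^3\big)^{2/3}(p_ip_j)^{1/3}\le2^{2/3}.$$

Outside $\mathcal D$ we have $p_i^2\le4p_ip_j$, so the Cauchy–Schwarz inequality gives

$$\sum_{\mathcal D^c}p_ix_{ij}^2\le\Big(\sum_{\mathcal D^c}p_i^2\Big)^{1/2}\le2.$$

The two bounds add to less than $4$. ∎

## Proof of Theorem 3

Let $f(y)=(y^+)^4$, so that $f''(y)=12(y^+)^2$. For $|r|\le1$, Taylor's theorem gives

$$f(y+r)\le f(y)+4(y^+)^3r+6(y^++1)^2r^2\le f(y)+4(y^+)^3r+12\{(y^+)^2+1\}r^2.$$

Put $\Psi_t=\sum_{i,j}f\{R_{ij}(t)\}$ and $x_{ij}=R_{ij}(t-1)^+$. For $i,j\in S_t$, the increment $r_{ij}$ satisfies

$$\mathsf E_tr_{ij}=p_t(i)\{\ell_t(i)-\ell_t(j)\},\qquad \mathsf E_tr_{ij}^2\le p_t(i).$$

The other increments are zero. The first-order terms sum to zero by (2). Applying Lemma 2 on $S_t$,

$$\mathsf E_t\Psi_t\le\Psi_{t-1}+12\sum_{i,j\in S_t}p_t(i)x_{ij}^2+12K\le\Psi_{t-1}+48\Psi_{t-1}^{1/2}+12K.$$

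By Jensen's inequality, $\psi_t=\mathsf E\Psi_t$ satisfies $\psi_t\le\psi_{t-1}+48\psi_{t-1}^{1/2}+12K$, with $\psi_0=0$.

Let $a_t=\sqrt{12Kt}$ and $u_t=24t+a_t$. Then $u_t^2=576t^2+48ta_t+12Kt$. Since $a_t\ge a_{t-1}$,

$$u_t^2-u_{t-1}^2\ge576(2t-1)+48a_{t-1}+12K\ge48u_{t-1}+12K.$$

Induction gives $\psi_t\le u_t^2$, which is the first claim. If $T\ge K$, then $u_T\le28T$, and so $\mathsf E(\mathsf{IR})\le\psi_T^{1/4}\le6\sqrt T$. ∎

## Proof of Theorem 4

### Part 1

Let $\xi_t$ be independent Bernoulli$(1/2)$ variables. Set $\ell_t(1)=\xi_t/2$, $\ell_t(2)=(1-\xi_t)/2$, and $\ell_t(i)=1$ for $i\ge3$. Let $N$ be the total number of plays of arms $i\ge3$. Each play of such an arm adds at least $1/2$ to $R_{i1}$, so $\mathsf{IR}\ge N/(2K)$. If $\mathsf EN\ge T/2$, we are done.

Suppose that $\mathsf EN<T/2$, and let

$$M_t=R_{12}(t)-R_{21}(t)=\sum_{s\le t}\mathbb 1\{A_s\le2\}\{\ell_s(1)-\ell_s(2)\}.$$

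This is a martingale with conditionally symmetric increments in $\{0,\pm1/2\}$. Thus $\mathsf EM_T^2=\mathsf E(T-N)/4\ge T/8$. Also $\mathsf EM_t^4\le\mathsf EM_{t-1}^4+\{6(t-1)+1\}/16$, which gives $\mathsf EM_T^4\le3T^2/16$. By Hölder's inequality,

$$\mathsf E|M_T|\ge(\mathsf EM_T^2)^{3/2}(\mathsf EM_T^4)^{-1/2}\ge\sqrt T/10.$$

Both $R_{12}(T)$ and $R_{21}(T)$ have mean zero. Therefore

$$\mathsf E(\mathsf{IR})\ge\mathsf E\max\{R_{12}(T),R_{21}(T)\}=\tfrac12\mathsf E|M_T|\ge\sqrt T/20.\qquad∎$$

### Part 2

Fix a bandit learner. Let $D=\lfloor\frac12\log_2K\rfloor$ and $m=2^D$, so that $\sqrt K/2<m\le\sqrt K$. Define

$$B=\min\Big\{\frac{T}{8K},\ \frac{\sqrt{T\log m}}{1000}\Big\},\qquad\Delta=\frac{1200\,mB}{T},\qquad\tau=\Big\lceil\frac B\Delta\Big\rceil,\qquad b=\Big\lceil\frac{B}{m\Delta}\Big\rceil.$$

We have $\Delta\le150/\sqrt K$ and $B/(m\Delta)=T/(1200m^2)\ge K/1200$. Hence, for $K_0$ large enough,

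$$\Delta\le\tfrac18,\qquad\tau\le\frac{2B}{\Delta},\qquad b\le\frac{2B}{m\Delta},\qquad64\sqrt m\le\frac m6,\qquad 2m\le K.$$

It suffices to prove that $\mathcal R^{\rm band}(K,T)\ge B/240$. If $B<12\sqrt T$, this follows from part 1. We therefore assume that $B\ge12\sqrt T$.

**The adversary.** Identify $2m-1$ arms with the nodes of a complete binary tree with $m$ leaves and root $o$. Leaves have height $0$. One further arm, denoted $*$, is the *probe*. All remaining arms are *spare*.

The adversary runs trials $e=1,\dots,m$ in order. In trial $e$, the *leader* is the $e$th leaf from the left. The nodes on the path from $o$ to the leader are *active*, and the other nodes are *inactive*. Let $G_1,\dots,G_m$ be independent Bernoulli$(1/16)$ variables. The losses in trial $e$ are as follows.

| Arm | Loss |
|---|---|
| Active node of height $k$ | $\frac12-\Delta(3/4)^k$ |
| Inactive node | $\frac12+\Delta$ |
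| Spare arm | $1$ |
| Probe, if $G_e=0$ | Bernoulli$(\frac12+\Delta)$, drawn afresh in each round |
| Probe, if $G_e=1$ | Bernoulli$(\frac12-2\Delta)$, drawn afresh in each round |

A trial ends after the first round in which one of the following occurs:

- **(L)** the leader has been played $\tau$ times in this trial;
- **(P)** the probe has been played $b$ times in this trial;
- **(F)** $R_{ij}(t)\ge B$ for some pair with $i\ne*$ and $j\ne*$.

These conditions depend only on the actions. Condition (P) cannot occur in the same round as (L) or (F), since those require a play of an arm other than the probe.

The adversary *wins* in trial $e$ if (F) occurs, or if (L) occurs and $G_e=1$. It *stops* after a win or after trial $m$, whichever comes first. Once it has stopped, all losses are $0$.

**Step 1. The adversary stops by round $T$.** Suppose that it has not stopped at the end of round $t$. Then $R_{ij}(s)<B$ for all $s\le t$ and all $i,j\ne*$. We count the plays in the first $t$ rounds.

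*Spare arms.* Each play of a spare arm $i$ adds at least $1/2$ to $R_{io}$. Spare arms are therefore played at most $2KB\le T/4$ times in total.

*The probe.* It is played at most $mb\le2B/\Delta$ times.

*Active nodes.* Each leaf is played at most $\tau$ times while active. Now let $v$ be a node of height $k\ge1$, with left child $v_1$ and right child $v_2$. It is active during one block of consecutive trials. In the first half of the block $v_1$ is active, and in the second half $v_2$ is. Let $N_1$ and $N_2$ count the plays of $v$ in the two halves.

Before the block, all three nodes are inactive, so $R_{vv_1}$ and $R_{vv_2}$ are zero when the block begins. During the block, the loss of $v$ exceeds that of its active child by

$$d_k=\frac\Delta3\Big(\frac34\Big)^k.$$

In the first half, each play of $v$ lowers $R_{vv_2}$ by at most $2\Delta$. Hence $N_1d_k<B$ and $N_2d_k-2\Delta N_1<B$. Since $d_k\le\Delta$,

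$$N_1+N_2\le\frac{2B}{d_k}+\frac{2\Delta B}{d_k^2}\le\frac{4\Delta B}{d_k^2}=\frac{36B}{\Delta}\Big(\frac{16}9\Big)^k.$$

There are $m2^{-k}$ nodes of height $k$. The total number of plays of active nodes is therefore at most

$$m\tau+\frac{36mB}{\Delta}\sum_{k\ge1}\Big(\frac89\Big)^k\le\frac{290\,mB}{\Delta}.$$

*Inactive nodes.* The root is always active. For a node $v\ne o$, a play while inactive raises $R_{vo}$ by at least $\Delta$, and a play while active lowers it by at most $\Delta$. So the inactive plays of $v$ exceed its active plays by at most $B/\Delta$. Summing over nodes gives at most $292\,mB/\Delta$ plays.

Adding the four counts and using $mB/\Delta=T/1200$,

$$t\le\frac T4+\frac{584\,mB}{\Delta}<\frac{3T}4.$$

Thus the adversary stops by round $T$ on every sample path.

**Step 2. A win gives regret at least $B$ in terms of mean losses.** Let $\mu_t$ be the mean of $\ell_t(*)$ given $(G_1,\dots,G_m)$ and the past. Define $\bar R_{ij}$ as $R_{ij}(T)$ with $\ell_t(*)$ replaced by $\mu_t$. Note that $\max_{i,j}\bar R_{ij}\ge0$.

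After a win through (F), some pair has $\bar R_{ij}=R_{ij}(T)\ge B$. Now consider a win through (L), with leader $\lambda$. In earlier trials $\lambda$ was inactive, so its loss $\frac12+\Delta$ was at least $\mu_t$. In the winning trial, each of its $\tau$ plays adds $\Delta$ to $\bar R_{\lambda*}$. Hence $\bar R_{\lambda*}\ge\Delta\tau\ge B$.

**Step 3. Few trials can sample the probe lightly.** Suppose that trial $e$ is started, and condition on everything that happened before it. The variable $G_e$ is independent of this history. For $g\in\{0,1\}$, let $P_g$ be the conditional law, given $G_e=g$, of the actions and observed losses during the trial. Let $\mathcal E$ be the event that the trial ends through (L) or (F). Call the trial *light* if $P_0(\mathcal E)\ge1/2$, and *heavy* otherwise. This classification depends only on the history before the trial.

The laws $P_0$ and $P_1$ differ only through the observed probe losses, of which there are at most $b$. The divergence between Bernoulli laws with means $y$ and $z$ is at most $(y-z)^2/\{z(1-z)\}$. With $y=\frac12+\Delta$ and $z=\frac12-2\Delta\ge\frac14$, this is at most $48\Delta^2$. By the chain rule,

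$$\mathrm{KL}(P_0\|P_1)\le48\Delta^2b\le\frac{96\Delta B}{m}=\frac{115200\,B^2}{T}\le\frac14\log m.$$

Data processing gives $\mathrm{KL}(P_0\|P_1)\ge P_0(\mathcal E)\log\{1/P_1(\mathcal E)\}-\log2$. In a light trial, it follows that $P_1(\mathcal E)\ge1/(4\sqrt m)$.

The adversary wins whenever $G_e=1$ and $\mathcal E$ occurs. So the conditional probability of a win in a light trial is at least $1/(64\sqrt m)$. There is at most one win overall. Hence the expected number $\nu$ of light trials satisfies

$$\nu\le64\sqrt m\le m/6.\tag{6}$$

**Step 4. Heavy trials give regret to the probe.** A play of the probe in trial $e$ changes $\bar R_{*o}$ by at least $\Delta$ if $G_e=0$, and by at least $-2\Delta$ if $G_e=1$. In a heavy trial with $G_e=0$, the probe is played $b$ times with probability at least $1/2$. The conditional expected contribution of a heavy trial to $\bar R_{*o}$ is therefore at least

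$$\frac{15}{16}\cdot\frac{\Delta b}2-\frac1{16}\cdot2\Delta b\ge\frac{\Delta b}3.$$

The conditional expected contribution of a light trial is at least $-\Delta b/8$.

If the probability of a win is at least $1/2$, Step 2 gives $\mathsf E\max_{i,j}\bar R_{ij}\ge B/2$. Otherwise, by Step 1, all $m$ trials are run with probability at least $1/2$. The expected number of heavy trials is then at least $m/2-\nu$, and (6) gives

$$\mathsf E\bar R_{*o}\ge\Delta b\Big\{\frac{m/2-\nu}{3}-\frac\nu8\Big\}\ge\Delta b\Big(\frac m6-\frac\nu2\Big)\ge\frac{\Delta bm}{12}\ge\frac B{12}.$$

In both cases, $\mathsf E\max_{i,j}\bar R_{ij}\ge B/12$.

**Step 5. Returning to realized losses.** Let $Z_i=\sum_{t\le T}\mathbb 1\{A_t=i\}\{\ell_t(*)-\mu_t\}$. Only the probe's losses were replaced in Step 2, so $|R_{ij}(T)-\bar R_{ij}|\le|Z_i|$ for all $i,j$.

Given $(G_1,\dots,G_m)$, the past and $A_t$, the variable $\ell_t(*)-\mu_t$ has mean zero and variance at most $1/4$. Thus $\sum_i\mathsf EZ_i^2\le T/4$, and so $\mathsf E\max_i|Z_i|\le\sqrt T/2$. Since $B\ge12\sqrt T$,

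$$\mathsf E(\mathsf{IR})\ge\frac B{12}-\frac{\sqrt T}2\ge\frac B{24}.\qquad∎$$

## Proof of Corollary 1

For player $v$, set $\ell_t(i)=L_v(i,A_{t,-v})$, where $A_{t,-v}$ denotes the other players' actions in round $t$. Given the past, this vector is independent of the action of player $v$. The other players therefore form an adversary in the sense of Section 2.

Apply part 2 of Theorem 2 with $\delta/n$ in place of $\delta$. Its proof remains valid when $K$ is an upper bound on the number of arms. By a union bound, with probability at least $1-\delta$ every player has

$$\mathsf{IR}\le8\sqrt{T\log(nK/\delta)}\le\varepsilon T.$$

For the empirical distribution of play, the left side of the equilibrium inequality for $(v,i,j)$ equals $R_{ij}(T)/T$ for player $v$. Every such inequality therefore holds. ∎
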